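\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\cS{\mathcal S}
\def\cL{\mathcal L}
\def\Op{\operatorname{Op}}
\def\tr{\operatorname{tr}}
\def\Sp{\mathrm{Sp}}
\def\We{\mathrm{We}}
\def\sm{\smallskip}

\begin{document}

\title{The Weyl map, Schatten classes and Lagrangian tomograms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the norm of the Weyl map from a Lebesgue space on $\R^{2n}$ to a Schatten class, for all pairs of exponents for which the map is bounded. The norm is computed on thermal states, and away from the boundary of this range all maximizers are Gaussian. As consequences we obtain sharp bounds for the Lagrangian tomogram of a mixed state, the best constant in the Hausdorff--Young inequality on the Heisenberg group for all exponents, and the $p\to r$ norms of multimode attenuators and amplifiers for $p\le 2\le r$.
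\end{abstract}

\maketitle

\section{Introduction}

In quantum tomography a state is recorded by a family of probability distributions, one for each Lagrangian subspace of phase space. This family, the tomogram, is obtained by integrating the Wigner function over affine Lagrangian subspaces. Marmo, Michor and Neretin \cite{MMN} described the image of this Lagrangian Radon transform and inverted it. To recover the state one must then pass from functions to operators by the Weyl map. They ask which families of distributions give quantum states after these two steps.

Positivity of the resulting operator can be expressed by an infinite system of matrix inequalities \cite{Kastler}, \cite{LM}. It is also natural to ask for a quantitative answer. How sharp can the tomogram of a state with a given amount of mixing be? By how much can the Weyl map amplify an error in the data? When functions are measured in Lebesgue norms and operators in Schatten norms, these two questions are dual. Both ask for the norm of the Weyl map.

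The admissible exponents fill a triangle. Apart from the trivial Hilbert space case, the norm has been known on one side of the triangle, by Lieb's inequality for ambiguity functions \cite{Lieb1}. On another side Klein and Russo \cite{KR} found it at a discrete set of points, given by even integers. The remaining points of that side are the main obstacle to the sharp Hausdorff--Young inequality on the Heisenberg group, see \cite{CMMP}.

The aim of this paper is to find the norm on the whole triangle. The extremal states are the thermal states of the harmonic oscillator, with a temperature that depends on the exponents. Lagrangian subspaces are used twice. A Fourier transform along one of them reduces the problem to an inequality for integral operators. The freedom to choose this subspace, provided by the Weil representation, then identifies all maximizers.

Gaussian optimality is not automatic in this subject. For instance, it fails for some mixed Strichartz norms \cite{GNO}, which are norms of a tomogram along a circle of Lagrangian subspaces. We do not discuss how many subspaces are needed to determine a state; for this see \cite{FH}.

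\section{Introducing the inequalities}

\subsection*{The Weyl map}
For $z=(u,v)\in\R^n\oplus\R^n$ consider the unitary operator
$$U(z)\varphi(x)=e^{iu\cdot(x+v/2)}\varphi(x+v)$$
in $L^2(\R^n)$. We equip phase space with the measure $dm=(2\pi)^{-n}dz$. The \emph{characteristic function} of an operator $T$ and the \emph{Weyl map} of a function $f$ are
$$\chi_T(z)=\tr\bigl(TU(z)\bigr),\qquad \Op f=\int f(z)U(z)\,dm(z).$$
We have $T=\Op(\chi_T(-\,\cdot))$, $\|\chi_T\|_2=\|T\|_2$, and
\begin{equation}\label{eq:dual}
\tr(T\Op f)=\int\chi_T\,f\,dm ,
\end{equation}
see \cite{Folland}. For a state $T$, the restriction of $\chi_T$ to a Lagrangian subspace is the Fourier transform of the corresponding distribution of the tomogram.

\subsection*{The norm}
Put
\begin{equation}\label{eq:Gamma}
\Gamma_{p,q}=\sup_{\nu\ge1}\ \frac12\Bigl(\frac2{q\nu}\Bigr)^{1/q}\bigl((\nu+1)^p-(\nu-1)^p\bigr)^{1/p},
\qquad
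b_q=\Bigl(\frac{(q')^{1/q'}}{q^{1/q}}\Bigr)^{1/2}.
\end{equation}

\begin{theorem}\label{th:main}
Let $2<q<\infty$, $1\le p\le q'$, $n\ge1$.

{\rm a)} For all $T\in\cS^p$ and $f\in L^{q'}$,
\begin{equation}\label{eq:main}
\|\chi_T\|_q\le\Gamma_{p,q}^{\,n}\,\|T\|_p,\qquad
\|\Op f\|_{p'}\le\Gamma_{p,q}^{\,n}\,\|f\|_{q'} .
\end{equation}
The constant is the best possible in both inequalities.

{\rm b)} Let $1<p<q'$. The supremum in \eqref{eq:Gamma} is attained at $\nu=\coth t$, where $t$ is the unique positive root of
$$\tanh t=(q-1)\tanh\bigl((p-1)t\bigr).$$
The first inequality in \eqref{eq:main} is an equality if and only if
\begin{equation}\label{eq:maximizer}
\chi_T(z)=c\,\exp\Bigl\{-\frac\nu4|gz|^2+\ell(z)\Bigr\},
\end{equation}
where $c\in\mathbb C$, $g\in\Sp(2n,\R)$, and $\ell$ is a complex linear form. The second is an equality if and only if $f$ has this form with $(q-1)\nu$ in place of $\nu$.

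{\rm c)} For $p=q'$ we have $\Gamma_{p,q}=b_q^2$, and both inequalities are strict for nonzero $T$ and $f$.
\end{theorem}

{\sc Remarks.} a) There are no other nontrivial cases. For $q=2$, $p\le2$, and for $q=\infty$, $p=1$, the norm is $1$. For $p>q'$ the supremum \eqref{eq:Gamma} is infinite, and so is the norm. For $q<2$ the maps are unbounded by a theorem of Simon \cite{Simon}.

\sm

b) Let $\Pi\varphi(x)=\varphi(-x)$. Up to a constant factor and a linear change of variables, the Wigner function of $T$ is $\chi_{\Pi T}$. Since $\Pi$ is unitary, the theorem also gives the norms of the Wigner transform and of the usual Weyl quantization of symbols. \hfill$\square$

\subsection*{Earlier results}
The case $p=1$, where $\Gamma_{1,q}=(2/q)^{1/q}$, is due to Lieb \cite{Lieb1}. The case where $p=q'$ and $q$ is an even integer is due to Klein and Russo \cite{KR}. Their proof expands the Schatten norm as an iterated convolution, so evenness is essential to it. Partial results for other points with $p=q'$ are in \cite{CMMP}. To our knowledge the theorem is new for $1<p<q'$, and for $p=q'$ when $q$ is not even.

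\subsection*{Integral operators}
We write the kernel of an operator in $L^2(\R^n)$ in the variables
$$\xi=(x+y)/2,\qquad \eta=x-y,$$
and use the same letter for the operator and its kernel. Put
$$\|K\|_{q',q}=\Bigl(\int\Bigl(\int|K(\xi,\eta)|^q\,d\xi\Bigr)^{q'/q}d\eta\Bigr)^{1/q'} .$$

\begin{theorem}\label{th:kernel}
For $2<q<\infty$ and $q\le r\le\infty$,
$$\|K\|_r\le\bigl(\Gamma_{r',q}/b_q\bigr)^n\,\|K\|_{q',q},$$
and the constant is the best possible.
\end{theorem}

For $r=\infty$ this is a consequence of the sharp Young inequality \cite{Beckner}, \cite{BL}. Lieb \cite{Lieb1} combined that inequality with the sharp Hausdorff--Young inequality. We follow his scheme, with Theorem \ref{th:kernel} in place of Young's inequality. A related estimate, with the mixed norm taken along rows and columns rather than diagonals, was proved by Russo \cite{Russo}.

\subsection*{The method}
To prove Theorem \ref{th:kernel} we connect the Schatten norm with the mixed norm by a continuous family of norms, and show that this family is monotone. Such families were used for Gaussian hypercontractivity by Janson \cite{Janson}; see \cite{IV} for their relation to the argument of Beckner \cite{Beckner}. Second variations of Schatten norms were used in a similar spirit in \cite{BCL}. The new ingredient is Proposition \ref{pr:local}. It compares second variations at an operator $A$ and at $A\otimes\sigma$, where $\sigma$ is a thermal state. The difference of the two turns out to be a sum of squares.

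Applications are collected in Section \ref{sec:appl}.

\subsection*{Notation}
\begin{itemize}
\item $s'$ is the exponent conjugate to $s$.
\item $\cS^s$ is the Schatten class, $\|T\|_s=(\tr|T|^s)^{1/s}$, and $\|T\|_\infty$ is the operator norm.
\item For a function on phase space, $\|f\|_s$ is the norm in $L^s=L^s(\R^{2n},dm)$.
\item A \emph{Gaussian} is a function $c\,e^{-Q+\ell}$, where $c\ne0$, $Q$ is a real positive definite quadratic form, and $\ell$ is a complex linear form.
\item $B^\pm=(B\pm B^*)/2$.
\end{itemize}

\section{Symmetries. Thermal states}

\subsection*{Symmetries}
The Weil representation satisfies
$$\We(g)\,\Op f\,\We(g)^{-1}=\Op(f\circ g^{-1}),\qquad g\in\Sp(2n,\R).$$
Translations of $f$ and multiplications of $f$ by unitary characters correspond, up to a phase, to the maps $\Op f\mapsto U(z_1)\Op f\,U(z_2)$. All these operations preserve both sides of \eqref{eq:main}.

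\subsection*{Fourier transform along a Lagrangian subspace}
We use the following theorem of Beckner \cite{Beckner}. For $2<q<\infty$,
\begin{equation}\label{eq:beckner}
\Bigl(\int\Bigl|\int\varphi(u)e^{iu\cdot\xi}du\Bigr|^q\frac{d\xi}{(2\pi)^n}\Bigr)^{1/q}\le b_q^n\Bigl(\int|\varphi(u)|^{q'}du\Bigr)^{1/q'} .
\end{equation}
By Lieb \cite{Lieb2}, equality holds if and only if $\varphi$ is zero or a Gaussian.

The kernel of $\Op f$ is
$$K_f(\xi,\eta)=(2\pi)^{-n}\int f(u,-\eta)e^{iu\cdot\xi}\,du .$$
Therefore
\begin{equation}\label{eq:slice}
\|K_f\|_{q',q}\le b_q^n\,\|f\|_{q'} .
\end{equation}
Equality holds if and only if the restriction of $f$ to almost every translate of the Lagrangian subspace $\R^n\oplus0$ is zero or a Gaussian.

\subsection*{Thermal states}
Let $n=1$. For $\nu>0$ put $f_\nu(z)=e^{-\nu|z|^2/4}$ and $\rho_\nu=\Op f_\nu$. Then $\chi_{\rho_\nu}=f_\nu$, and the kernel of $\rho_\nu$ is
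\begin{equation}\label{eq:mehler}
(\pi\nu)^{-1/2}\exp\{-\xi^2/\nu-\nu\eta^2/4\}.
\end{equation}
By the Mehler formula, $\rho_\nu$ is diagonal in the Hermite basis, with eigenvalues $\frac2{\nu+1}\bigl(\frac{\nu-1}{\nu+1}\bigr)^k$, $k\ge0$. Hence
\begin{equation}\label{eq:norms}
\|f_\nu\|_s=\Bigl(\frac2{s\nu}\Bigr)^{1/s},\qquad
N_s(\nu):=\|\rho_\nu\|_s=2\bigl((\nu+1)^s-|\nu-1|^s\bigr)^{-1/s}.
\end{equation}
Thus $\Gamma_{p,q}$ is the supremum of $\|f_\nu\|_q/\|\rho_\nu\|_p$ over the \emph{thermal states} $\rho_\nu$, $\nu\ge1$. For $\nu=\coth t$ the ratio of consecutive eigenvalues is $e^{-2t}$. In particular, $(\rho_{\coth t})^s$ is a multiple of $\rho_{\coth st}$.

\begin{lemma}\label{l:k}
{\rm a)} For $m>1$ the function $\tanh(mt)/\tanh t$ decreases strictly on $(0,\infty)$ from $m$ to $1$.

{\rm b)} For $1<s<\infty$ and $\nu=\coth t$,
$$-\nu\frac{d}{d\nu}\log N_s(\nu)=\frac1{k_s(\nu)},\qquad k_s(\nu):=1+\frac{\tanh t}{\tanh((s-1)t)} .$$
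As $\nu$ runs from $1$ to $\infty$, the value $k_s(\nu)$ moves from $2$ to $s'$, strictly monotonically if $s\ne2$.

{\rm c)} For $2<q<\infty$ and $1\le p\le q'$ we have
$$\Gamma_{p,q}\le\tfrac12(2/q)^{1/q}(2p)^{1/p},$$
with equality for $p=1$ and for $p=q'$. In particular $\Gamma_{q',q}=b_q^2$.
\end{lemma}

{\sc Proof.} a) The logarithmic derivative is $2m/\sinh 2mt-2/\sinh 2t<0$.

b) Since $\nu\pm1=e^{\pm t}/\sinh t$, the left side equals $\cosh t\,\sinh((s-1)t)/\sinh st$. This is $1/k_s$ by the addition formula. Monotonicity follows from a).

c) By concavity,
$$(\nu+1)^p-(\nu-1)^p=p\int_{-1}^1(\nu+x)^{p-1}dx\le2p\,\nu^{p-1}.$$
The power of $\nu$ that remains in \eqref{eq:Gamma} is $1/p'-1/q\le0$. For the equalities take $\nu=1$ and $\nu\to\infty$ respectively. \hfill$\square$

\section{Second variation of the Schatten norm}

In this section and the next one we fix $2<q<r<\infty$ and put $m=r-1$. Define the even functions
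$$c_+(t)=\frac{\sinh mt}{\sinh t},\qquad c_-(t)=\frac{\cosh mt}{\cosh t},$$
with $c_+(0)=m$. By Lemma \ref{l:k}a) there is a unique $\tau>0$ such that
\begin{equation}\label{eq:tau}
\frac{c_+(\tau)}{c_-(\tau)}=\frac{\tanh m\tau}{\tanh\tau}=q-1 .
\end{equation}

\subsection*{Derivatives}
Let $H$ be a separable Hilbert space. On $\cS^r(H)$ put
$$\Phi(A)=\|A\|_r^r,\qquad \psi(A)=\|A\|_r^q .$$
We write $\Phi'(A)B$ and $\Phi''(A)[B]$ for the first and second derivatives of $\Phi(A+\epsilon B)$ at $\epsilon=0$, $\epsilon\in\R$, and similarly for $\psi$. If $A=V|A|$ is the polar decomposition, then
\begin{equation}\label{eq:first}
\Phi'(A)B=r\operatorname{Re}\tr\bigl(|A|^{r-1}V^*B\bigr).
\end{equation}

\begin{lemma}\label{l:hess}
The expression $\Phi''(A)[B]$ is jointly continuous in $(A,B)$ and is bounded by $\mathrm{const}\cdot\|A\|_r^{r-2}\|B\|_r^2$. If $A$ is diagonal with entries $\alpha_i>0$ and $t_{ij}=\frac12\log(\alpha_j/\alpha_i)$, then
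\begin{equation}\label{eq:hess}
\Phi''(A)[B]=r\sum_{i,j}(\alpha_i\alpha_j)^{r/2-1}\Bigl(c_+(t_{ij})|B^+_{ij}|^2+c_-(t_{ij})|B^-_{ij}|^2\Bigr).
\end{equation}
\end{lemma}

This is standard; stronger statements are in \cite{PS}. We recall the argument.

\sm

{\sc Proof.} Put $\widehat A=\bigl(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\bigr)$, so that $2\Phi(A)=\tr|\widehat A|^r$. Let $d(x,y)$ be the divided difference of the function $r|x|^{r-2}x$. It is continuous, and $0\le d(x,y)\le r(r-1)(|x|^{r-2}+|y|^{r-2})$. For matrices the Daleckii--Krein formula \cite[Section V.3]{Bhatia} gives
$$2\Phi''(A)[B]=\sum_{i,j}d(\lambda_i,\lambda_j)\,|\widehat B_{ij}|^2$$
in an eigenbasis of $\widehat A$ with eigenvalues $\lambda_i$.

The right side makes sense for $A,B\in\cS^r$, and H\"older's inequality gives the stated bound. For $B$ of finite rank it is continuous in $A$, as one sees by approximating $d$ by polynomials. Together with the bound this gives joint continuity. Hence Taylor's formula with integral remainder extends from matrices to $\cS^r$.

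If $A$ is diagonal in a basis $(v_i)$, the eigenvectors of $\widehat A$ are $(v_i,\pm v_i)/\sqrt2$, with eigenvalues $\pm\alpha_i$. This gives \eqref{eq:hess}. \hfill$\square$

\sm

Since $q>2$, it follows that $\psi=\Phi^{q/r}$ is of class $C^2$ on every finite-dimensional subspace of $\cS^r$. Its derivatives have polynomial growth and vanish at $A=0$.

\subsection*{The reference state}
Let $\sigma$ be the positive multiple of $\rho_{\coth\tau}$ with $\|\sigma\|_r=1$, and let $G(\xi,\eta)$ be its kernel. Let $P(\xi,\eta)$ be a polynomial on $\R^2$ with coefficients in $\cS^r(H)$. Denote by $[P]$ the operator in $H\otimes L^2(\R)$ with kernel $PG$. It belongs to $\cS^r$, and $[A]=A\otimes\sigma$ for a constant polynomial $A$.

Let $\gamma$ be the Gaussian probability measure on $\R^2$ with density proportional to
\begin{equation}\label{eq:gamma}
\exp\{-q\,\xi^2\tanh\tau-q'\eta^2\coth\tau/4\}.
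\end{equation}
We write $\E$, $\E_\xi$, $\E_\eta$ for expectations with respect to $\gamma$ and its two factors. The variables
$$\hat\xi=(2q\tanh\tau)^{1/2}\,\xi,\qquad \hat\eta=(\tfrac12q'\coth\tau)^{1/2}\,\eta$$
are independent and standard normal.

\begin{lemma}\label{l:mean}
$\psi'(A\otimes\sigma)[P]=\psi'(A)\,\E P$, where the left side is the derivative in the direction $[P]$.
\end{lemma}

{\sc Proof.} By \eqref{eq:first} it suffices to show that $\tr(\sigma^{m}[P])=\E P$ for scalar $P$. This trace is the integral of $P$ against the product of the kernels of $\sigma^m$ and $\sigma$. By \eqref{eq:mehler} the product is proportional to
$$\exp\{-(\tanh m\tau+\tanh\tau)\xi^2-(\coth m\tau+\coth\tau)\eta^2/4\}.$$
By \eqref{eq:tau} this is \eqref{eq:gamma}. The total mass is $\tr\sigma^r=1$. \hfill$\square$

\subsection*{Two scalar inequalities}

\begin{lemma}\label{l:scalar}
For $t\in\R$ and $X,Y\in\mathbb C$,
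\begin{align*}
\frac{c_+(\tau+t)|X+Y|^2+c_+(\tau-t)|X-Y|^2}2&\le c_-(\tau)c_+(t)|X|^2+c_+(\tau)c_-(t)|Y|^2,\\
\frac{c_-(\tau+t)|X+Y|^2+c_-(\tau-t)|X-Y|^2}2&\le c_-(\tau)c_-(t)|X|^2+c_+(\tau)c_+(t)|Y|^2 .
\end{align*}
\end{lemma}

{\sc Proof.} For real $a,b,u,v$ with $u^2\ne v^2$ we have the identity
\begin{multline*}
a|X|^2+b|Y|^2-\frac12\Bigl(\frac{au+bv}{u+v}|X+Y|^2+\frac{au-bv}{u-v}|X-Y|^2\Bigr)\\
=\frac{b-a}{u^2-v^2}\,|vX-uY|^2 .
\end{multline*}

For the first inequality take
$$a=c_-(\tau)c_+(t),\quad b=c_+(\tau)c_-(t),\quad u=\cosh\tau\sinh t,\quad v=\sinh\tau\cosh t.$$
The addition formula gives $(au\pm bv)/(u\pm v)=c_+(\tau\pm t)$. The number $u^2-v^2$ has the sign of $|t|-\tau$. So does $b-a$, because $c_+/c_-$ decreases on $[0,\infty)$. The case $|t|=\tau$ follows by continuity.

For the second inequality take
$$a=c_-(\tau)c_-(t),\quad b=c_+(\tau)c_+(t),\quad u=\cosh\tau\cosh t,\quad v=\sinh\tau\sinh t.$$
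Now $(au\pm bv)/(u\pm v)=c_-(\tau\pm t)$. Here $u^2>v^2$, and $b\ge a$ because $c_+\ge c_-$. \hfill$\square$

\subsection*{Comparison of second variations}

\begin{proposition}\label{pr:local}
Let $A,B,C\in\cS^r(H)$, $A\ne0$, and $M=[\hat\xi B+\hat\eta C]$. Then
\begin{equation}\label{eq:local}
\psi''(A)[B]+\psi''(A)[C]-\psi''(A\otimes\sigma)[M]\ \ge\ \Bigl(1-\frac{q'}q\Bigr)\frac{(\psi'(A)C)^2}{\psi(A)} .
\end{equation}
\end{proposition}

{\sc Proof.} By continuity we may assume that $H$ is finite-dimensional and $A$ is invertible. Multiplying $A,B,C$ on the left and on the right by the same unitary matrices, we make $A$ diagonal with entries $\alpha_i>0$.

\sm

1) \emph{The matrix of $M$.} The eigenvalues $\sigma_k$ of $\sigma$ satisfy $\sigma_k^r=(1-e^{-2r\tau})e^{-2r\tau k}$. Put $g_k=\sqrt{\sigma_k\sigma_{k+1}}$, so that $\sigma_k=g_ke^{\tau}$ and $\sigma_{k+1}=g_ke^{-\tau}$. Let $x$ denote the operator of multiplication by the coordinate. Its nonzero entries in the Hermite basis are $x_{k+1,k}=x_{k,k+1}=\sqrt{(k+1)/2}$. The operators with kernels $\xi G$ and $\eta G$ are $(x\sigma+\sigma x)/2$ and $x\sigma-\sigma x$. Hence the nonzero entries of $[\hat\xi]$ and $[\hat\eta]$ are
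$$[\hat\xi]_{k+1,k}=[\hat\xi]_{k,k+1}=\sqrt q\,e_k,\qquad
[\hat\eta]_{k+1,k}=-[\hat\eta]_{k,k+1}=\sqrt{q'}\,e_k,$$
where $e_k=g_k\sqrt{(k+1)\sinh\tau\cosh\tau}$. Therefore
$$M^\pm_{(i,k+1),(j,k)}=e_k\bigl(\sqrt q\,B^\pm_{ij}+\sqrt{q'}\,C^\mp_{ij}\bigr).$$
The transposed entries have the same moduli, and all other entries vanish.

\sm

2) \emph{Summation over $k$.} We apply \eqref{eq:hess} to $A\otimes\sigma$. For the pair of indices $(i,k+1)$, $(j,k)$ the argument of $c_\pm$ is $\tau+t_{ij}$, which does not depend on $k$. Next, $\sum_k(k+1)g_k^r=1/(2\sinh r\tau)$. By \eqref{eq:tau},
$$2\sum_kg_k^{r-2}e_k^2=\frac{\sinh\tau\cosh\tau}{\sinh r\tau}=\frac1{c_+(\tau)+c_-(\tau)}=\frac1{q\,c_-(\tau)}=\frac1{q'c_+(\tau)} .$$
With $\lambda=c_-(\tau)^{-1/2}$ and $\mu=c_+(\tau)^{-1/2}$ we obtain
\begin{multline}\label{eq:quantum}
\Phi''(A\otimes\sigma)[M]=r\sum_{i,j}(\alpha_i\alpha_j)^{r/2-1}\Bigl(c_+(\tau+t_{ij})\,|\lambda B^+_{ij}+\mu C^-_{ij}|^2\\
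+c_-(\tau+t_{ij})\,|\lambda B^-_{ij}+\mu C^+_{ij}|^2\Bigr).
\end{multline}

\sm

3) \emph{Terms with $i\ne j$.} Exchanging $i$ and $j$ changes the sign of $t_{ij}$ and the relative sign inside each modulus. Apply the first inequality of Lemma \ref{l:scalar} with $X=\lambda B^+_{ij}$, $Y=\mu C^-_{ij}$, and the second with $X=\lambda B^-_{ij}$, $Y=\mu C^+_{ij}$. We see that the mean of the two large brackets in \eqref{eq:quantum} with indices $(i,j)$ and $(j,i)$ is at most
$$c_+(t_{ij})\bigl(|B^+_{ij}|^2+|C^+_{ij}|^2\bigr)+c_-(t_{ij})\bigl(|B^-_{ij}|^2+|C^-_{ij}|^2\bigr).$$
This is the corresponding bracket in $\Phi''(A)[B]+\Phi''(A)[C]$.

\sm

4) \emph{Terms with $i=j$.} The numbers $B^+_{ii}$, $C^+_{ii}$ are real, and $B^-_{ii}$, $C^-_{ii}$ are imaginary. By \eqref{eq:tau} the bracket in \eqref{eq:quantum} equals
$$(q-1)(B^+_{ii})^2+(q'-1)(C^+_{ii})^2+|B^-_{ii}|^2+|C^-_{ii}|^2 .$$
The bracket in $\Phi''(A)[B]+\Phi''(A)[C]$ has $r-1$ in place of both $q-1$ and $q'-1$. Since $\Phi'(A)B=r\sum\alpha_i^{r-1}B^+_{ii}$, the Cauchy--Schwarz inequality gives
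\begin{align*}
\Phi''(A)[B]+\Phi''(A)[C]&-\Phi''(A\otimes\sigma)[M]\\
&\ge r\sum_i\alpha_i^{r-2}\Bigl((r-q)(B^+_{ii})^2+(r-q')(C^+_{ii})^2\Bigr)\\
&\ge\frac{(r-q)(\Phi'(A)B)^2+(r-q')(\Phi'(A)C)^2}{r\,\Phi(A)} .
\end{align*}

\sm

5) Finally,
$$\psi''=\frac qr\,\Phi^{q/r-1}\Bigl(\Phi''-\frac{r-q}{r}\,\frac{(\Phi')^2}{\Phi}\Bigr).$$
We have $\Phi(A\otimes\sigma)=\Phi(A)$, and $\Phi'(A\otimes\sigma)M=0$ because the diagonal of $M$ vanishes. So the left side of \eqref{eq:local} is at least
$$\frac{q(q-q')}{r^2}\,\Phi(A)^{q/r-2}\bigl(\Phi'(A)C\bigr)^2 .$$
This is the right side of \eqref{eq:local}. \hfill$\square$

\section{A monotone family of norms}

\begin{proposition}\label{pr:flow}
For every polynomial $P$ on $\R^2$ with coefficients in $\cS^r(H)$,
$$\bigl\|[P]\bigr\|_r\le\Bigl(\E_\eta\bigl(\E_\xi\|P(\xi,\eta)\|_r^q\bigr)^{q'/q}\Bigr)^{1/q'} .$$
\end{proposition}

{\sc Proof.} We write $w=(\xi,\eta)$, and similarly $w_1$, $w_2$. Put $\theta=q'/q\in(0,1)$ and fix $\delta>0$. For $0\le s\le1$ define
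$$P_s(w)=\bigl[\,w_2\mapsto P(\sqrt s\,w+\sqrt{1-s}\,w_2)\,\bigr],\qquad
J(s)=\E_\eta\bigl(\delta+\E_\xi\,\psi(P_s(w))\bigr)^{\theta}.$$
Here $P_s(w)$ is an operator in $H\otimes L^2(\R)$. We have $P_0(w)=[P]$ and $P_1(w)=P(w)\otimes\sigma$. So it suffices to prove $J(0)\le J(1)$ and let $\delta\to0$. Since $J$ is continuous, it is enough to show that it has a nonnegative right derivative at each $s\in[0,1)$.

\sm

1) \emph{An intermediate variable.} For small $h>0$ put
$$T_h(w,w_1)=\bigl[\,w_2\mapsto P(\sqrt s\,w+\sqrt h\,w_1+\sqrt{1-s-h}\,w_2)\,\bigr].$$
We can treat $w_1$ in two ways. First, let $w_1$ be distributed according to $\gamma$, independently of $w$. Then $(\sqrt s\,w+\sqrt h\,w_1)/\sqrt{s+h}$ has law $\gamma$, and
\begin{equation}\label{eq:way1}
J(s+h)=\E_{\eta,\eta_1}\bigl(\delta+\E_{\xi,\xi_1}\psi(T_h(w,w_1))\bigr)^\theta .
\end{equation}

Secondly, regard $w_1$ as the variable of a kernel. The operator $[T_h(w,\cdot)]$ acts in $H\otimes L^2(\R^2)$ and has the kernel
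$$P(\sqrt s\,w+\sqrt h\,w_1+\sqrt{1-s-h}\,w_2)\,G(w_1)G(w_2).$$
Conjugation by a rotation of $\R^2$ applies this rotation to both $(\xi_1,\xi_2)$ and $(\eta_1,\eta_2)$. It preserves $G(w_1)G(w_2)$. Hence $[T_h(w,\cdot)]$ is unitarily equivalent to $P_s(w)\otimes\sigma$, and
\begin{equation}\label{eq:way2}
\psi\bigl([T_h(w,\cdot)]\bigr)=\psi(P_s(w)).
\end{equation}

\sm

2) \emph{Expansion in $h$.} We have
$$T_h(w,w_1)=A+\sqrt h\,(\hat\xi_1B+\hat\eta_1C)+hR(w_1)+O(h^{3/2}),$$
where $A=P_s(w)$ and $R$ is a polynomial in $w_1$. All coefficients depend polynomially on $w$. The remainder is a polynomial in $(w,w_1)$ of bounded degree with coefficients $O(h^{3/2})$. All these operators lie in one finite-dimensional subspace of $\cS^r$.

Put $M=[\hat\xi_1B+\hat\eta_1C]$. We expand \eqref{eq:way2} to order $h$ and use Lemma \ref{l:mean}, with $H\otimes L^2(\R)$ in place of $H$. This gives
\begin{equation}\label{eq:drift}
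\psi'(A)\,\E R=-\tfrac12\,\psi''(A\otimes\sigma)[M].
\end{equation}

Now we expand \eqref{eq:way1}. Put $F(\eta)=\delta+\E_\xi\psi(A)$. Then
\begin{multline*}
\delta+\E_{\xi,\xi_1}\psi(T_h)=F+\sqrt h\,\hat\eta_1\,\E_\xi\psi'(A)C\\
+h\,\E_\xi\Bigl(\psi'(A)\,\E_{\xi_1}R+\tfrac12\psi''(A)[B]+\tfrac12\hat\eta_1^2\,\psi''(A)[C]\Bigr)+o(h).
\end{multline*}
We raise this to the power $\theta$, take $\E_{\eta,\eta_1}$, and use \eqref{eq:drift}. The derivatives of $x^\theta$ are bounded on $[\delta,\infty)$, and those of $\psi$ grow polynomially. So all remainders, divided by $h$, are bounded by polynomials, and dominated convergence applies. The result is
\begin{multline*}
\lim_{h\downarrow0}\frac{J(s+h)-J(s)}h
=\frac\theta2\,\E_\eta F^{\theta-1}\Bigl\{\E_\xi\Bigl(\psi''(A)[B]+\psi''(A)[C]-\psi''(A\otimes\sigma)[M]\Bigr)\\
-(1-\theta)\frac{(\E_\xi\psi'(A)C)^2}F\Bigr\}.
\end{multline*}

\sm

3) \emph{The sign.} By the Cauchy--Schwarz inequality,
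$$\bigl(\E_\xi\psi'(A)C\bigr)^2\le F\cdot\E_\xi\frac{(\psi'(A)C)^2}{\psi(A)} ,$$
where the quotient is taken to be zero if $A=0$. By Proposition \ref{pr:local}, the expression in braces is nonnegative. \hfill$\square$

\section{The norm of the Weyl map. Proof of Theorems \ref{th:kernel} and \ref{th:main}a)}

\subsection*{The case $2<q<r<\infty$}
Put $Y=\|G\|_{q',q}^{-1}$. We extend the mixed norm to $\cS^r(H)$-valued kernels by replacing the modulus with $\|\cdot\|_r$. By \eqref{eq:mehler} and \eqref{eq:gamma}, the right side in Proposition \ref{pr:flow} is $Y\|PG\|_{q',q}$. Kernels of the form $PG$ are dense for the mixed norm, because Hermite functions span a dense subspace of the Schwartz space. Thus
\begin{equation}\label{eq:onemode}
\|K\|_r\le Y\|K\|_{q',q}
\end{equation}
for all $\cS^r(H)$-valued kernels on $\R\times\R$.

Let $K$ be a Schwartz kernel on $\R^n\times\R^n$. Write $\xi=(\xi_1,\bar\xi)$ and $\eta=(\eta_1,\bar\eta)$. We apply \eqref{eq:onemode} with $H=L^2(\R^{n-1})$ and use induction on $n$. This bounds $\|K\|_r$ by $Y^n$ times the norm of $K$ in
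$$L^{q'}_{\eta_1}L^q_{\xi_1}L^{q'}_{\bar\eta}L^q_{\bar\xi}.$$
Since $q\ge q'$, Minkowski's inequality shows that exchanging the two middle norms can only increase this expression. Hence $\|K\|_r\le Y^n\|K\|_{q',q}$. By density this holds for all kernels of finite mixed norm. Equality holds for $\sigma^{\otimes n}$.

Together with \eqref{eq:slice} we get
$$\|\Op f\|_r\le(Yb_q)^n\|f\|_{q'},$$
with equality for $f=f_{\coth\tau}^{\otimes n}$. Let $p=r'$. By \eqref{eq:dual}, the map $T\mapsto\chi_T$ from $\cS^p$ to $L^q$ has the same norm. This norm is attained at the operator dual to $\sigma^{\otimes n}$, namely $(\sigma^{r-1})^{\otimes n}$, which is a multiple of $\rho_{\coth m\tau}^{\otimes n}$. Since $\Gamma_{p,q}$ is the supremum of the ratio over thermal states, we conclude that $Yb_q=\Gamma_{p,q}$.

The supremum is attained at $\nu=\coth t$ with $t=m\tau$. As $(p-1)m=1$, equation \eqref{eq:tau} is the equation for $t$ in Theorem \ref{th:main}b). We also note that
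\begin{equation}\label{eq:params}
k_p(\nu)=q,\qquad \coth\tau=(q-1)\nu,\qquad k_r(\coth\tau)=q' .
\end{equation}

\subsection*{The cases $r=q$ and $r=\infty$}
For a Schwartz kernel, $\|K\|_r$ is continuous in $r\in[q,\infty]$. By Lemma \ref{l:k}c), the upper limit of $\Gamma_{r',q}$ at either end of this interval does not exceed its value at that end. So the inequality of Theorem \ref{th:kernel} passes to the limit. It implies \eqref{eq:main} by \eqref{eq:slice} and \eqref{eq:dual}.

In all cases the states $\rho_\nu^{\otimes n}$ show that the constant in \eqref{eq:main} cannot be lowered. By \eqref{eq:slice}, the same is then true for Theorem \ref{th:kernel}. \hfill$\square$

\section{Maximizers. End of proof of Theorem \ref{th:main}}

\subsection*{Functions that are Gaussian on Lagrangian subspaces}

\begin{lemma}\label{l:lagr}
Let $f\in L^{q'}$ be nonzero. Assume that for every Lagrangian subspace $L$ the restriction of $f$ to almost every translate of $L$ is zero or a Gaussian. Then $f$ is a Gaussian.
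\end{lemma}

{\sc Proof.} Every vector $h\in\R^{2n}$ lies in a Lagrangian subspace. So the set $\{f\ne0\}$ is invariant under every translation, up to a null set. Hence $f\ne0$ almost everywhere.

The argument of a Gaussian is affine. Thus $\varphi=f/|f|$ satisfies $\varphi(z+h)\varphi(z-h)=\varphi(z)^2$ for every $h$ and almost every $z$. Equivalently,
$$\varphi(z_1)=\overline{\varphi(z_2)}\,\varphi\bigl((z_1+z_2)/2\bigr)^2$$
for almost all $(z_1,z_2)$. Averaging over $z_2$ in a ball, we see that $\varphi$ coincides almost everywhere with a continuous function. A continuous branch of its argument satisfies Jensen's equation, and so is affine.

The function $F(u,v)=\log|f(u,v)|$ is a polynomial of degree at most $2$ in $u$ for almost every $v$, and in $v$ for almost every $u$. By Fubini's theorem we can choose interpolation nodes $u_j$ for quadratic polynomials so that each $F(u_j,\cdot)$ is a polynomial and
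$$F(u,v)=\sum_j l_j(u)F(u_j,v)$$
almost everywhere, where $l_j$ are the Lagrange polynomials. So $F$ is a polynomial. Its third difference with any step $h$ vanishes, hence $\deg F\le2$. Since $f\in L^{q'}$, the quadratic part of $F$ is negative definite. \hfill$\square$

\subsection*{Proof of statements b) and c)}
Let $1<p\le q'$ and $r=p'$. Let $f\ne0$ give equality in the second inequality of \eqref{eq:main}. Then so does $f\circ g$ for every $g\in\Sp(2n,\R)$. By Theorem \ref{th:kernel}, the inequality \eqref{eq:slice} must be an equality for each $f\circ g$. The symplectic group is transitive on Lagrangian subspaces, so $f$ is a Gaussian by Lemma \ref{l:lagr}.

By a translation and a multiplication by a character we remove the linear form. By Williamson's normal form for positive definite quadratic forms (see \cite{Folland}), a symplectic transformation then makes $f$ a multiple of $f_{\nu_1}\otimes\dots\otimes f_{\nu_n}$. Each $\nu_j$ must maximize
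$$\Theta(\nu)=N_r(\nu)/\|f_\nu\|_{q'},\qquad \nu>0 .$$
By \eqref{eq:norms}, $\Theta(\nu)=\nu^{2/q'-1}\Theta(1/\nu)$. Since $q'<2$, a maximum cannot occur for $\nu<1$. For $\nu\ge1$,
$$\nu\frac d{d\nu}\log\Theta(\nu)=\frac1{q'}-\frac1{k_r(\nu)},$$
and $k_r$ decreases strictly from $2$ to $r'=p$.

If $p=q'$, then $\Theta$ increases strictly on $[1,\infty)$, so there is no maximizer. If $p<q'$, the only maximum is the root of $k_r=q'$. By \eqref{eq:params} this root is $(q-1)\nu$, with $\nu$ as in the theorem.

Now let $T\ne0$ give equality in the first inequality. By \eqref{eq:dual}, the function $f=|\chi_T|^{q-2}\,\overline{\chi_T}$ gives equality in the second. This is impossible for $p=q'$, and it gives \eqref{eq:maximizer} for $p<q'$.

Conversely, all the functions listed in b) are obtained from the thermal maximizers by symmetries. The value of $\Gamma_{q',q}$ was found in Lemma \ref{l:k}c). \hfill$\square$

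\section{Tomograms, the Heisenberg group, Gaussian channels}\label{sec:appl}

\subsection*{Tomograms}
Let $\cL$ be the Lagrangian Grassmannian, with its $\mathrm U(n)$-invariant probability measure $dL$. Let $\rho$ be a state. For $L\in\cL$ the operators $U(z)$, $z\in L$, commute. So there is a probability measure $w_L$ on $L$ with Fourier transform
$$\widehat w_L(z)=\chi_\rho(z),\qquad z\in L.$$
The family $(w_L)$ is the tomogram of $\rho$. It is the Lagrangian Radon transform of the Wigner function; compare the fiber-wise Fourier transform in \cite{MMN}. Let $\omega_k$ be the area of the unit sphere in $\R^k$.

\begin{corollary}
Let $2<q<\infty$ and $1\le p\le q'$. The tomogram of every state $\rho$ satisfies
$$\int_{\cL}\int_L|\widehat w_L(z)|^q\,|z|^n\,dz\,dL\ \le\ (2\pi)^n\,\frac{\omega_n}{\omega_{2n}}\,\Gamma_{p,q}^{\,nq}\,(\tr\rho^p)^{q/p}.$$
The constant is the best possible. For $1<p<q'$ equality holds exactly on the orbit of the thermal state $\rho_\nu^{\otimes n}$ under the affine symplectic group, where $\nu$ is as in Theorem {\rm\ref{th:main}b)}.
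\end{corollary}

{\sc Proof.} The group $\mathrm U(n)$ is transitive on the unit sphere of $\R^{2n}$. In polar coordinates the left side therefore equals $(\omega_n/\omega_{2n})\int|\chi_\rho|^q\,dz$, and Theorem \ref{th:main} applies. For a state we have $\chi_\rho(0)=1$ and $\chi_\rho(-z)=\overline{\chi_\rho(z)}$. So in \eqref{eq:maximizer} we must have $c=1$, and $\ell$ is purely imaginary. \hfill$\square$

\subsection*{The Heisenberg group}
Realize the Heisenberg group as $\R^{2n}\times\R$ with Haar measure $dz\,dt$. Its Schr\"odinger representations are
$$\pi_\lambda(u,v,t)=e^{i\lambda t}\,U\bigl(\operatorname{sgn}\lambda\cdot|\lambda|^{1/2}u,\ |\lambda|^{1/2}v\bigr),\qquad\lambda\ne0,$$
and the Plancherel measure is $d\mu=(2\pi)^{-n-1}|\lambda|^nd\lambda$. The following statement was proved for even $q$ in \cite{KR}, and the reduction to the Weyl map is also taken from there.

\begin{corollary}
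For every $2<q<\infty$,
$$\Bigl(\int\|\pi_\lambda(F)\|_q^q\,d\mu(\lambda)\Bigr)^{1/q}\le b_q^{\,2n+1}\,\|F\|_{L^{q'}(dz\,dt)} .$$
The constant is the best possible, and it is not attained.
\end{corollary}

{\sc Proof.} Put $F^\lambda(z)=\int F(z,t)e^{i\lambda t}dt$. After a linear change of variables, Theorem \ref{th:main} with $p=q'$ gives
\begin{equation}\label{eq:heis}
\bigl(|\lambda|/2\pi\bigr)^{n/q}\,\|\pi_\lambda(F)\|_q\le b_q^{2n}\,\|F^\lambda\|_{L^{q'}(dz)} .
\end{equation}
We take the norm in $L^q(d\lambda/2\pi)$ and move it inside $L^{q'}(dz)$ by Minkowski's inequality. Then we apply \eqref{eq:beckner} in the variable $t$. This proves the inequality. It is strict for $F\ne0$, because \eqref{eq:heis} is strict whenever $F^\lambda\ne0$.

For $F=\exp\{-M|z|^2-t^2\}$ the last two steps are equalities. For each $\lambda\ne0$ the ratio of the two sides of \eqref{eq:heis} tends to $1$ as $M\to\infty$, by \eqref{eq:norms}. By Fatou's lemma the constant cannot be lowered. \hfill$\square$

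\subsection*{Attenuators and amplifiers}
Losses, amplification and Gaussian noise in a tomographic experiment are described by the channels $\Lambda$ on $n$ modes given by
$$\chi_{\Lambda T}(z)=\chi_T(\kappa z)\,e^{-\epsilon|z|^2/4},\qquad \kappa>0,\quad\epsilon>0,\quad\epsilon\ge|1-\kappa^2| .$$
De Palma, Trevisan and Giovannetti conjectured that their norms $\cS^p\to\cS^r$ can be computed on thermal states, see \cite{DTG2}. This was proved for $p=1$ in \cite{GHG}, for $p=r$ in \cite{FL}, and for quantum-limited channels on one mode in \cite{DTG1}. We obtain the range $p\le2\le r$ for any number of modes.

\begin{corollary}
For $1<p\le2\le r<\infty$ and $p<r$,
$$\|\Lambda\|_{\cS^p\to\cS^r}=\max_{\nu>1}\Bigl(\frac{N_r(\kappa^2\nu+\epsilon)}{N_p(\nu)}\Bigr)^n .$$
\end{corollary}

{\sc Proof.} Put $\mu=\kappa^2\nu+\epsilon$. Then $\Lambda\rho_\nu^{\otimes n}=\rho_\mu^{\otimes n}$. The ratio $N_r(\mu)/N_p(\nu)$ tends to zero as $\nu\to\infty$, and its logarithmic derivative is
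$$\frac1{\nu\,k_p(\nu)}-\frac{\kappa^2}{\mu\,k_r(\mu)} .$$
At $\nu=1$ this derivative is positive. Indeed, $k_p(1)=2$. If $\mu>1$, then $\mu k_r(\mu)>\mu+1\ge2\kappa^2$. If $\mu=1$, then $k_r(\mu)=2$ and $\kappa<1$.

So the maximum is attained at some $\nu>1$, and then also $\mu>1$. At this point put $q=k_p(\nu)$ and $s=k_r(\mu)$. The vanishing of the derivative means that $q\kappa^2\nu=s\mu$. Define $l$ by $1/l=1/s-1/q$; then $l\epsilon=s\mu$.

Theorem \ref{th:main} and H\"older's inequality give, for $T\in\cS^1$,
\begin{align*}
\|\Lambda T\|_r&\le\Gamma_{r',s'}^{\,n}\,\|\chi_{\Lambda T}\|_s\\
&\le\Gamma_{r',s'}^{\,n}\,\kappa^{-2n/q}\,\|f_\epsilon\|_l^n\,\|\chi_T\|_q\\
&\le\Gamma_{r',s'}^{\,n}\,\kappa^{-2n/q}\,\|f_\epsilon\|_l^n\,\Gamma_{p,q}^{\,n}\,\|T\|_p .
\end{align*}
The exponents are admissible by Lemma \ref{l:k}b). If $r=2$ or $p=2$, the corresponding step is the Plancherel identity, with $\Gamma_{2,2}=1$.

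Now take $T=\rho_\nu^{\otimes n}$. The first and third inequalities become equalities by \eqref{eq:params}. The second becomes an equality because $q\kappa^2\nu=l\epsilon$. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{BCL} K. Ball, E. A. Carlen, E. H. Lieb, \emph{Sharp uniform convexity and smoothness inequalities for trace norms}, Invent. Math. 115 (1994), 463--482.

\bibitem{Beckner} W. Beckner, \emph{Inequalities in Fourier analysis}, Ann. of Math. 102 (1975), 159--182.

\bibitem{Bhatia} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.

\bibitem{BL} H. J. Brascamp, E. H. Lieb, \emph{Best constants in Young's inequality, its converse, and its generalization to more than three functions}, Adv. Math. 20 (1976), 151--173.

\bibitem{CMMP} M. G. Cowling, A. Martini, D. M\"uller, J. Parcet, \emph{The Hausdorff--Young inequality on Lie groups}, Math. Ann. 375 (2019), 93--131.

\bibitem{DTG1} G. De Palma, D. Trevisan, V. Giovannetti, \emph{The one-mode quantum-limited Gaussian attenuator and amplifier have Gaussian maximizers}, Ann. Henri Poincar\'e 19 (2018), 2919--2953.

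\bibitem{DTG2} G. De Palma, D. Trevisan, V. Giovannetti, L. Ambrosio, \emph{Gaussian optimizers for entropic inequalities in quantum information}, J. Math. Phys. 59 (2018), 081101.

\bibitem{FH} X. Fang, S. Hou, \emph{The Pauli problem for finitely many quadratures}, arXiv:2612.01046.

\bibitem{Folland} G. B. Folland, \emph{Harmonic Analysis in Phase Space}, Princeton University Press, 1989.

\bibitem{FL} R. L. Frank, E. H. Lieb, \emph{Norms of quantum Gaussian multi-mode channels}, J. Math. Phys. 58 (2017), 062204.

\bibitem{GHG} V. Giovannetti, A. S. Holevo, R. Garc\'ia-Patr\'on, \emph{A solution of Gaussian optimizer conjecture for quantum channels}, Comm. Math. Phys. 334 (2015), 1553--1571.

\bibitem{GNO} F. Gon\c calves, G. Negro, D. Oliveira e Silva, \emph{Gaussians do not always maximize mixed-norm Strichartz inequalities for the Schr\"odinger equation}, arXiv:2609.11644.

\bibitem{IV} P. Ivanisvili, A. Volberg, \emph{From discrete flow of Beckner to continuous flow of Janson in complex hypercontractivity}, J. Funct. Anal. 276 (2019), 2716--2730.

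\bibitem{Janson} S. Janson, \emph{On complex hypercontractivity}, J. Funct. Anal. 151 (1997), 270--280.

\bibitem{Kastler} D. Kastler, \emph{The $C^*$-algebras of a free boson field}, Comm. Math. Phys. 1 (1965), 14--48.

\bibitem{KR} A. Klein, B. Russo, \emph{Sharp inequalities for Weyl operators and Heisenberg groups}, Math. Ann. 235 (1978), 175--194.

\bibitem{Lieb1} E. H. Lieb, \emph{Integral bounds for radar ambiguity functions and Wigner distributions}, J. Math. Phys. 31 (1990), 594--599.

\bibitem{Lieb2} E. H. Lieb, \emph{Gaussian kernels have only Gaussian maximizers}, Invent. Math. 102 (1990), 179--208.

\bibitem{LM} G. Loupias, S. Miracle-Sole, \emph{$C^*$-alg\`ebres des syst\`emes canoniques, I}, Comm. Math. Phys. 2 (1966), 31--48.

\bibitem{MMN} G. Marmo, P. W. Michor, Yu. A. Neretin, \emph{The Lagrangian Radon transform and the Weil representation}, J. Fourier Anal. Appl. 20 (2014), 321--361.

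\bibitem{PS} D. Potapov, F. Sukochev, \emph{Fr\'echet differentiability of $\cS^p$ norms}, Adv. Math. 262 (2014), 436--475.

\bibitem{Russo} B. Russo, \emph{On the Hausdorff--Young theorem for integral operators}, Pacific J. Math. 68 (1977), 241--253.

\bibitem{Simon} B. Simon, \emph{The Weyl transform and $L^p$ functions on phase space}, Proc. Amer. Math. Soc. 116 (1992), 1045--1047.

\end{thebibliography}

\end{document}
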